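\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\hJ}{\widehat J}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Fluctuation-induced first order transition in the $U(N)$ chiral model
and a constrained gas of Bessel zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the lattice ferromagnet with spins in $U(N)$ and symmetry group
$U(N)\times U(N)$. We prove that its mean field transition is continuous, and
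that the model nevertheless has a first order transition in two situations: on
$\mathbb Z^3$, for every $N\ge2$, with an exponentially decaying interaction of
sufficiently large range; and on $\mathbb Z^d$, for every $N\geq3$ and large
$d$, with nearest neighbor interaction. The first result establishes, for these
models, the discontinuity predicted by Pisarski and Wilczek.

The mean field problem is solved by writing the one-site integral as an average
over a Coulomb gas on the imaginary axis with an upper constraint. The
discontinuity comes from an equation of state that contains the leading
fluctuation correction and decreases on an explicit range of magnetizations.
\end{abstract}

\section{Introduction}

The $U(N)$ principal chiral model is the Gibbs measure
\begin{equation}\label{eq:model}
 \frac1Z\exp\Big(\beta N\sum_{x,y}J(x-y)\Re\Tr(S_xS_y^*)\Big)\prod_x dS_x
\end{equation}
on configurations of unitary $N\times N$ matrices $S_x$, $x\in\mathbb Z^d$. Here
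$dS$ is normalized Haar measure, $\beta>0$ is the inverse temperature, and
$J\geq0$ is an even function with $J(0)=0$ and $\sum_xJ(x)=1$. The measure is
invariant under $S_x\mapsto US_xV$ for unitary $U$ and $V$.

This is the chiral symmetry of $N$ massless quark flavors in the absence of the
axial anomaly. Pisarski and Wilczek \cite{PW} predicted that in three dimensions
it is broken through a first order transition for every $N\geq2$, even when mean
field theory gives a continuous one. Such transitions are called
fluctuation-induced. The mechanism goes back to Coleman and Weinberg \cite{CW}
and to Halperin, Lubensky and Ma \cite{HLM}; see \cite{Pat} for the chiral case
and \cite{KSS} for early mean field and numerical work on the lattice. The
prediction rests on an expansion around dimension four, and as a statement
about all models with this symmetry it is disputed \cite{PV}.

There are several rigorous methods for first order transitions. Koteck\'y and
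Shlosman \cite{KS} treated Potts models with many states, and van Enter and
Shlosman \cite{ES} treated continuous spins with a strongly nonlinear
interaction. Biskup and Chayes \cite{BC} showed that a discontinuous mean field
transition persists in high dimensions, and with Crawford \cite{BCC} they
extended this to spread-out interactions in $d=3$. All of these methods start
from a barrier between two phases that is visible in mean field theory or in a
rough comparison of energy and entropy. A fluctuation-induced transition has no
such barrier. To our knowledge it has remained an open problem to prove that
one occurs in any three-dimensional model with the symmetry of
\eqref{eq:model}.

In this paper we solve this problem for \eqref{eq:model} with
$J(x)\propto e^{-\gamma|x|_1}$, for each fixed small $\gamma>0$ and each
$N\ge2$. We also treat the nearest neighbor model in high dimensions for
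$N\geq 3$. It shows that mean field theory can give the wrong order for the
transition of a nearest neighbor ferromagnet in all large dimensions.

Two things have to be proved: that the mean field transition is continuous, and
that the true one is not. The first is a global statement about a unitary
matrix integral with an external source. We obtain it from an idea of Bleher,
Delvaux and Kuijlaars \cite{BDK}. They showed that a symmetric source acts on
the eigenvalues of a random matrix through an auxiliary measure on the
imaginary axis, which obeys an upper constraint. We use a finite $N$ form of
this description, in which the auxiliary particles occupy zeros of a Bessel
function. It reduces the mean field problem to multiples of unitary matrices.
Along these the mean field free energy is extremely flat, so flat that the
leading fluctuation correction decides the order of the transition. The second
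part of the paper computes that correction.

\section{Statement of results}

\subsection{Mean field theory}

Throughout, $N\geq2$ is fixed, and the positive constants $c,C$ may depend on
$N$. We write $X\asymp Y$ if $cY\le X\le CY$. Let $\M$ be the space of complex
$N\times N$ matrices, viewed as a real Euclidean space of dimension $n=2N^2$
with
\[
 (A,B)=\frac1N\Re\Tr(AB^*),\qquad |A|^2=(A,A).
\]
Unitary matrices have norm one. We put
\begin{equation}\label{eq:w}
 w(h)=\frac1n\log\int_{U(N)}e^{n(h,S)}\,dS,\qquad \omega(s)=w(sI),
\end{equation}
for $h\in\M$ and $s\in\mathbb R$. The mean field pressure is
\[
 \varphi(\beta)=\max_{h\in\M}\Phi_\beta(h),\qquad
 \Phi_\beta(h)=w(h)-\frac{|h|^2}{2\beta},
\]
and a maximizer $h$ corresponds to the magnetization $h/\beta$.

\begin{theorem}\label{thm:MF}
\begin{enumerate}
\item[\rm(a)] If $h$ has singular values $s_1,\dots,s_N$, then
$w(h)\le\frac1N\sum_j\omega(s_j)$.
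\item[\rm(b)] We have $w(h)<\frac12|h|^2$ for $h\ne0$, and
$w(h)\le\frac12|h|^2-c|h|^{2N+2}$ for $|h|\le2$.
\item[\rm(c)] For $\beta\le1$ the only maximizer of $\Phi_\beta$ is $h=0$. For
$1<\beta\le2$ we have $\varphi(\beta)\asymp(\beta-1)^{1+1/N}$, and every
maximizer satisfies $|h|\asymp(\beta-1)^{1/(2N)}$.
\end{enumerate}
\end{theorem}

Thus the magnetization and the energy are continuous at the mean field
transition $\beta=1$. Theorem~\ref{thm:MF} is proved in
Section~\ref{sec:onesite}.

\subsection{The two cases}

We consider the following interactions. Each comes with a small parameter
$\kappa$ and an exponent $\nu$.
\begin{itemize}
\item[] \textbf{Case A}: $d=3$, $N\geq2$, and $J(x)$ is proportional to
$e^{-\gamma|x|_1}$ for $x\neq0$. We put $\kappa=\gamma^3/(4\pi)$ and $\nu=1$.
\item[] \textbf{Case B}: $N\geq3$, and $J(x)=1/(2d)$ for $|x|_1=1$. We put
$\kappa=1/(2d)$ and $\nu=2$.
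\end{itemize}
Constants never depend on $\kappa$, and $o(\cdot)$ refers to $\kappa\to0$.

Let $p(\beta)$ be the infinite volume limit of $(n|\Lambda|)^{-1}\log Z$. It is
a convex function, and it tends to $\varphi$ as $\kappa\to0$, see
Lemma~\ref{lem:BC}. We write $e^\pm(\beta)=2p'_\pm(\beta)$ for twice its
one-sided derivatives. A translation invariant Gibbs state has energy and
magnetization
\[
 e=\sum_yJ(y)\,\E(S_0,S_y)\in[e^-(\beta),e^+(\beta)],\qquad m=\E S_0 .
\]
A first order transition is a point where $e^-(\beta)<e^+(\beta)$.

\subsection{First order transition}

We need the constants
\begin{equation}\label{eq:constants}
 \lambda=\frac{2N^2}{N^2-1},\qquad c_N=\frac{N^{2N}}{N!\,(N+1)!},\qquad
 u_*=\Big(\frac{\nu\lambda^{\nu/2}}{2Nc_N}\Big)^{\frac1{2N-\nu}},
\end{equation}
and the scale
\[
 \tau=\kappa^{\frac1{2N-\nu}}.
\]
The following is our main result.

\begin{theorem}\label{thm:main}
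In each of the Cases A and B there is $\kappa_0=\kappa_0(N)>0$ such that for
every $\kappa<\kappa_0$ there exists $\beta_*$ with
\[
 e^+(\beta_*)-e^-(\beta_*)\ \geq\ \tfrac13u_*^2\tau^2 .
\]
At $\beta_*$ there are two ergodic Gibbs states, with energies $e^\pm(\beta_*)$
and with magnetizations that satisfy $|m^\pm|^2=e^\pm(\beta_*)+O(\kappa)$.
Moreover, $\beta_*\to1$ as $\kappa\to0$, and
$e^+(\beta_*)\le C\kappa^{1/(N+1)}$.
\end{theorem}

Since $\kappa=o(\tau^2)$, the two magnetizations have different norms. For
$N=2$ in three dimensions the jump of the energy is at least $c\gamma^2$. In
all cases it disappears in the mean field limit.

\subsection{Equation of state}

Let $\hJ(k)=\sum_xJ(x)e^{ik\cdot x}$. An integral of a function of $k$ without
further indication is taken over $[-\pi,\pi]^d$ against normalized Lebesgue
measure. We put
\begin{equation}\label{eq:eps}
 \eps=\int\frac{\hJ^2}{1-\hJ},
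\end{equation}
which is of the same order as $\kappa$.

\begin{theorem}\label{thm:EOS}
Fix $0<a<A$. Suppose that $\beta\in[\frac12,2]$, and that one of the numbers
$e^\pm(\beta)$ equals $u^2\tau^2$ with $u\in[a,A]$. Then, uniformly in $\beta$
and $u$,
\begin{equation}\label{eq:EOS}
 \beta=1+\eps+\big(c_Nu^{2N}-\lambda^{\nu/2}u^\nu+o(1)\big)\tau^{2N}.
\end{equation}
\end{theorem}

The term $c_Nu^{2N}$ comes from mean field theory, and the negative term comes
from fluctuations. Their sum is strictly decreasing on $[0,u_*]$. Since the
energy increases with $\beta$, it cannot pass through this range continuously.

\subsection{About the proof}

The local field acting on a spin is $h_x=\beta\sum_yJ(x-y)S_y$, and in a Gibbs
state $m=\E\nabla w(h_0)$. Gaussian domination \cite{FSS,FILS} shows that $h_0$
fluctuates on the scale $\sqrt\eps$. This is the starting point of \cite{BC},
where the fluctuations are only estimated. Bricmont and Fontaine \cite{BF} used
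infrared bounds near a mean field critical point to find the first correction
to the critical temperature of scalar models. Here we need the dependence of
that correction on the magnetization, which is of smaller order.

When $m$ is close to $tI$, the traceless Hermitian part of $h_x$ has a mass of
order $t$, while the other components are essentially massless. We show that
only the massive part enters \eqref{eq:EOS}, and we compute its variance from a
linear equation. The result agrees with the one-loop approximation of
\cite{CW}. The nonlinear remainder in the linear equation is critical when
$N=\nu+1$. We control it by showing that Gaussian domination is asymptotically
an equality, which forces local averages of quadratic observables to
concentrate.

\subsection{Organization of the paper}

Section~\ref{sec:onesite} deals with the integral \eqref{eq:w} and proves
Theorem~\ref{thm:MF}. In Section~\ref{sec:states} we construct the Gibbs states
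that we work with. Theorem~\ref{thm:EOS} is proved in Section~\ref{sec:EOS} and
Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:discussion}
lists what remains open.

\section{The one-site integral}\label{sec:onesite}

\subsection{A constrained gas on the imaginary axis}

Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_0$, and
put $\mathcal Z=\{j_k^2/4:k\geq1\}$. We write $\Delta$ for the Vandermonde
product.

\begin{proposition}\label{prop:gas}
There is a probability measure $\mathbf P$ on the subsets $Y\subset\mathcal Z$
with $\lfloor N/2\rfloor$ elements, proportional to
$\Delta(Y)^2\prod_{z\in Y}z^{1-N}$. For every $h$ with singular values
$s_1,\dots,s_N$,
\begin{equation}\label{eq:gas}
 e^{nw(h)}=\mathbf E\prod_{i=1}^NF_Y(N^2s_i^2),\qquad
 F_Y(x)=\prod_{z\in\mathcal Z\setminus Y}\Big(1+\frac xz\Big).
\end{equation}
\end{proposition}

\begin{proof}
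Put $x_i=N^2s_i^2$, and assume first that these numbers are positive and
distinct. Let $f_k(x)=x^{k/2}I_k(2\sqrt x)$, with $I_k$ the modified Bessel
function. By \cite{BRT,SW},
\[
 e^{nw(h)}=\text{const}\cdot\frac{\det[f_{k-1}(x_i)]_{i,k=1}^N}{\Delta(x)},
\]
where the constant depends only on $N$. Let $r=\lfloor N/2\rfloor$. By the
recurrence $f_{k+1}=xf_{k-1}-kf_k$, column operations replace
$f_0,\dots,f_{N-1}$ by the functions $x^jf_0$ for $0\le j<N-r$ and $x^jf_1$ for
$0\le j<r$. Moreover,
\[
 f_0(x)=\prod_{z\in\mathcal Z}\Big(1+\frac xz\Big),\qquad
 \frac{f_1(x)}{f_0(x)}=\frac{xf_0'(x)}{f_0(x)}=\sum_{z\in\mathcal Z}\frac x{x+z}.
\]
Take the factor $f_0(x_i)$ out of row $i$, and truncate the last sum to
finitely many terms. The function $x^{j+1}/(x+z)$ differs from
$(-z)^{j+1}/(x+z)$ by a polynomial of degree $j<N-r$, which can be removed by
column operations. The Cauchy--Binet formula and the Cauchy--Vandermonde
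determinant then turn the determinant into
\[
 \pm\Delta(x)\prod_if_0(x_i)\sum_{|Y|=r}
 \frac{\Delta(Y)^2\prod_{z\in Y}z}{\prod_i\prod_{z\in Y}(x_i+z)},
\]
with a sign that depends only on $N$. All terms are positive, so the truncation
can be removed by monotone convergence. The factors $(1+x_i/z)^{-1}$ are
bounded below uniformly in $z$, and hence the weights in the statement are
summable. This proves \eqref{eq:gas} up to a constant factor. By continuity it
extends to all $x_i\geq0$, and $h=0$ shows that the factor is one.
\end{proof}

\begin{remark}
In the variable $s$ the set $\mathcal Z$ corresponds to the points
$\pm ij_k/(2N)$, which have density $2N/\pi$ on the imaginary axis. Each holds
at most one particle, and about $N$ of them are occupied. After division by
$2N$ these are the constraint $a/\pi$ and the mass $1/2$ of the auxiliary
measure in \cite{BDK}, with $a=1$. The criterion in \cite[Theorem 2.1(b)]{BDK}
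for that constraint to be active has the same form as the criterion of Br\'ezin
and Gross \cite{BG} for the strong coupling phase of \eqref{eq:w}. We do not
need this limit. The Nikishin structure of the Bessel functions is due to
Coussement and Van Assche \cite{CV}, and Hardy and Kuijlaars \cite{HK} derived
a similar discrete gas from it for Wishart matrices.
\end{remark}

\subsection{Proof of Theorem \ref{thm:MF}}

Part (a) is H\"older's inequality applied to \eqref{eq:gas}, since
$\mathbf E\,F_Y(N^2s^2)^N=e^{n\omega(s)}$.

The moment $M_k=\int|\Tr S|^{2k}dS$ counts the permutations of $k$ letters with
no increasing subsequence longer than $N$, see \cite{Rains}. Thus $M_k=k!$ for
$k\le N$, $M_{N+1}=(N+1)!-1$, and $M_k\le k!$ for all $k$. From
$e^{n\omega(s)}=\sum_kM_k(Ns)^{2k}/(k!)^2$ we get $\omega(s)<s^2/2$ for $s>0$,
and
\begin{equation}\label{eq:omega}
 \omega(s)=\frac{s^2}2-\frac{c_N}{2N+2}\,s^{2N+2}+O(s^{2N+4}),\qquad s\to0 .
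\end{equation}
Hence $s^2/2-\omega(s)\asymp s^{2N+2}$ on $[0,2\sqrt N]$. Part (b) follows from
this, part (a) and Jensen's inequality.

The case $\beta\le1$ of part (c) is immediate from (b). For $1<\beta\le2$,
optimizing over $h=sI$ gives $\varphi(\beta)\geq c(\beta-1)^{1+1/N}$. A
maximizer satisfies $h=\beta\nabla w(h)$, so $|h|\le2$, and by (b)
\[
 c(\beta-1)^{1+1/N}\le\varphi(\beta)\le\tfrac12(\beta-1)|h|^2-c|h|^{2N+2}.
\]
This gives the remaining claims. \qed

\subsection{Expansion around multiples of the identity}

The function $w$ is even and real analytic, and $w(UhV)=w(h^*)=w(h)$ for
unitary $U,V$. Its gradient is the mean of the probability measure proportional
to $e^{n(h,S)}dS$, and $n^{-1}\nabla^2w$ is the covariance. In particular,
\begin{equation}\label{eq:hess0}
 \nabla^2w(h)=\mathrm{Id}+O(|h|^2).
\end{equation}
Let $L\subset\M$ be the space of traceless Hermitian matrices. It has dimension
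$N^2-1=n/\lambda$. We write $A^L$ for the orthogonal projection of $A$ onto
$L$, and $(E_i)$ for an orthonormal basis of $\M$.

\begin{lemma}\label{lem:taylor}
Let $s\geq0$ be small and let $\delta\in\M$ be bounded.
\begin{enumerate}
\item[\rm(a)] The Hessian $\nabla^2w(sI)$ acts on $L$ as a scalar
$\chi=1-\lambda s^2+O(s^{2N})$.
\item[\rm(b)] There is a quadratic map $q:\M\to L$ with $\sum_iq(E_i)=0$ such
that
\[
 (\nabla w(sI+\delta))^L=\chi\delta^L+s\,q(\delta)
 +O(s^3|\delta|^2+|\delta|^3).
\]
\item[\rm(c)] We have
\begin{multline*}
 (I,\nabla w(sI+\delta))=\omega'(s)+\omega''(s)(I,\delta)-\lambda s|\delta^L|^2
 -\tfrac\lambda2(\delta^L,\delta\delta^*)\\
 +O(s^{2N-1}|\delta|^2+s^2|\delta|^3+s|\delta|^4+|\delta|^5).
\end{multline*}
\item[\rm(d)] Let $h=\diag(s_1,\dots,s_N)$ be small and real, and put
$b_i=s_i^2-|h|^2$ and $|b|=\max_i|b_i|$. Then $\nabla w(h)$ is diagonal with
entries $s_i\big(1-\frac\lambda2b_i+O(|h|^2|b|+|h|^{2N})\big)$.
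\end{enumerate}
\end{lemma}

\begin{proof}
The Hessian at $sI$ commutes with unitary conjugation and with $A\mapsto A^*$.
So it preserves $\mathbb RI$, $L$ and the space of anti-Hermitian matrices, and
it is a scalar $\chi$ on $L$. On $\mathbb RI$ it equals $\omega''(s)$.
Expanding $w(se^K)=\omega(s)$ to second order in an anti-Hermitian $K$ shows
that it equals $\omega'(s)/s$ on the third space. Since $|S|=1$, its trace is
$n(1-\omega'(s)^2)$. Therefore
\[
 \omega''+N^2\omega'/s+(N^2-1)\chi=2N^2(1-\omega'^2).
\]
By \eqref{eq:omega} this proves (a), and the other two eigenvalues are
$1+O(s^{2N})$. These expansions are analytic in $s$ and may be differentiated.

The quartic Taylor term $W$ of $w$ is a combination of $(\Tr hh^*)^2$ and
$\Tr(hh^*)^2$. It vanishes at $h=I$ by \eqref{eq:omega}, so
$W(h)=-\alpha|(hh^*)^L|^2$ for some $\alpha$. Hence
\begin{equation}\label{eq:W}
 W(sI+\delta)=-\alpha\big(4s^2|\delta^L|^2+4s(\delta^L,\delta\delta^*)
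 +|(\delta\delta^*)^L|^2\big),
\end{equation}
and comparison with (a) gives $\alpha=\lambda/8$.

Part (b) is Taylor's formula with
$q(\delta)=\frac12(\nabla^4w(0)[I,\delta,\delta,\cdot])^L$. The sum
$\sum_iq(E_i)$ is an element of $L$ that is invariant under conjugation, so it
vanishes. For (c), expand $\partial_sw(sI+\delta)$ in $\delta$. The quadratic
term is $\frac12\partial_s(\delta,\nabla^2w(sI)\delta)$, and the cubic term is
given by \eqref{eq:W} up to $O(s^2|\delta|^3)$. For the remainder we use
$\nabla^5w(h)=O(|h|)$.

In (d), the gradient is real and diagonal by symmetry, with entries
$N\partial w/\partial s_i$. Near zero, $w$ is a symmetric analytic function of
the $s_i^2$. Write it as $\omega(|h|)-\frac\alpha N\sum_ib_i^2+w_1$. As a
function of the $s_i^2$, the remainder $w_1$ vanishes to third order at the
origin, and by symmetry it vanishes together with its gradient where $b=0$. Its
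gradient in these variables is therefore $O(|h|^2|b|)$, and (d) follows.
\end{proof}

\section{Gibbs states}\label{sec:states}

\subsection{The interaction}

For $\theta>0$ define
\[
 K_\theta=\sum_{j\geq1}(1+\theta)^{-j}J^{*j}\geq0,\qquad
 \widehat K_\theta=\frac{\hJ}{\theta+1-\hJ},\qquad
 \sum_xK_\theta(x)=\frac1\theta,
\]
and
\[
 G(\theta)=\sum_xK_\theta(x)J(x)=\int\frac{\hJ^2}{\theta+1-\hJ}
 =\eps-\theta\int\frac{\hJ^2}{(1-\hJ)(\theta+1-\hJ)} .
\]

\begin{lemma}\label{lem:kernel}
Let $\kappa$ be small and $0<\theta\le1$.
\begin{enumerate}
\item[\rm(a)] $\eps\asymp\kappa$ and $\max_xJ(x)\le C\eps$.
\item[\rm(b)] $0\le\eps-G(\theta)\le C\eps\theta^{\nu/2}$, and
$\eps-G(\theta)=(1+o(1))\kappa\theta^{\nu/2}$ as $\kappa,\theta\to0$.
\item[\rm(c)] The integral $\int\hJ^2(1-\hJ)^{-1}(\theta+1-\hJ)^{-2}$ is at
most $C\eps\theta^{-3/2}$ in Case A, and at most $C\eps$ in Case B.
\end{enumerate}
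\end{lemma}

\begin{proof}
In Case A we have $\hJ=(g-g_0)/(1-g_0)$, where
\[
 g(k)=\prod_{i=1}^3\Big(1+\frac{\sin^2(k_i/2)}{\sinh^2(\gamma/2)}\Big)^{-1},
 \qquad g_0=\int g=\tanh^3(\gamma/2).
\]
Hence $J\le C\gamma^3$, $\int\hJ^2\asymp\gamma^3$, and
$1-\hJ\asymp\min(1,|k|^2/\gamma^2)$. The region $|k|>\gamma$ contributes
$O(\gamma^3)$ to each of the integrals
$\int\hJ^2(1-\hJ)^{-1}(\theta+1-\hJ)^{-j}$, $j=0,1,2$. The estimates follow by
integrating over $|k|\le\gamma$. For the asymptotics in (b), substitute
$k=\gamma\sqrt\theta\,k'$. Then $(1-\hJ)/\theta\to|k'|^2$, and dominated
convergence gives
\[
 \frac{\eps-G(\theta)}{\gamma^3\sqrt\theta}\to
 \int_{\mathbb R^3}\frac{dk'}{(2\pi)^3|k'|^2(1+|k'|^2)}=\frac1{4\pi}.
\]

In Case B, $\hJ=d^{-1}\sum_i\cos k_i$, so $\int\hJ^2=\kappa$ and
$\int\hJ^6=O(d^{-3})$. The integral $\int(1-\hJ)^{-6}$ is finite for $d\geq13$,
and it is nonincreasing in $d$ by Jensen's inequality. The Cauchy--Schwarz
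inequality gives $\int\hJ^2(1-\hJ)^{-j}=\kappa+O(d^{-3/2})$ for $j=1,2,3$. All
claims follow from this.
\end{proof}

Since $N\geq\nu+1$ in both cases, we have
\begin{equation}\label{eq:scales}
 \eps\asymp\tau^{2N-\nu},\qquad \eps\le C\tau^{2+\nu}.
\end{equation}
These relations will be used constantly.

\subsection{Gaussian domination}

We use the following standard facts \cite[Chapters 4 and 14--16]{Geo}. Limits
of the periodic measures \eqref{eq:model} are translation invariant Gibbs
states, and so are limits of such states along a convergent sequence of
temperatures. Almost all ergodic components of a translation invariant Gibbs
state are Gibbs states.

In a Gibbs state, the law of $S_x$ given the other spins is proportional to
$e^{n(h_x,S)}dS$, where $h=\beta J*S$. Hence
\begin{equation}\label{eq:eta}
 \eta_x=S_x-\nabla w(h_x)
\end{equation}
has conditional mean zero and conditional covariance $n^{-1}\nabla^2w(h_x)$.

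Both interactions are reflection positive, see \cite{FILS,BCC}. Gaussian
domination \cite{FSS,FILS} therefore holds on even tori. In any limit of
periodic measures it states that
\begin{equation}\label{eq:GD}
 \E\exp\sum_x(v_x,S_x)\le\exp\Big(\frac1{2n\beta}\int\frac{|\hat v|^2}{1-\hJ}\Big)
\end{equation}
for all finitely supported $v:\mathbb Z^d\to\M$ with $\sum_xv_x=0$.

We write $\|\cdot\|_r$ for the norm in $L^r$ of a state. For a stationary field
the site is omitted from this norm. Put
\[
 \theta_1=\sqrt\tau,\qquad \psi=\theta_1K_{\theta_1},
\]
so that $\psi$ is a probability distribution on $\mathbb Z^d$. Fix a finite set
$\mathcal V\subset\M$ of unit vectors such that the squares $(\cdot,v)^2$,
$v\in\mathcal V$, span all quadratic forms on $\M$.

\begin{proposition}\label{prop:state}
Let $\beta\in[\frac12,2]$ and $e\in\{e^-(\beta),e^+(\beta)\}$. There is an
ergodic Gibbs state with energy $e$ for which the field $\xi_x=h_x-\beta m$,
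its spectral measure $\sigma$, and the variables
$Y_v=\sum_x\psi(x)(\xi_x,v)^2$ satisfy
\begin{align}
 \|\xi\|_6&\le C\sqrt\eps,\label{eq:S1}\\
 \int(\tau^2+1-\hJ)^{-2}\,d\sigma&\le C\tau^{2\nu-2},\label{eq:S2}\\
 \|(Y_v-\beta\eps/n)_+\|_2&\le C\eps\tau^{1/8},\qquad v\in\mathcal V.\label{eq:S3}
\end{align}
Moreover,
\begin{equation}\label{eq:S4}
 0\le e-|m|^2\le C\eps,\qquad 1-\frac{1+\eps}\beta\le e .
\end{equation}
\end{proposition}

\begin{proof}
Take limits of periodic measures at points $\beta_j$ where $p$ is
differentiable, and let $\beta_j\to\beta$ from the appropriate side. A
subsequence converges to a translation invariant Gibbs state $P$ at $\beta$
that satisfies \eqref{eq:GD} and has energy $e$. As $e$ is an endpoint of
$[e^-,e^+]$, almost every ergodic component of $P$ has energy $e$.

Under $P$, let $m$ denote the spatial average of the spins. It is a random
matrix, equal to the magnetization in each component. For finitely supported
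$v$, apply \eqref{eq:GD} to $v-(\sum_x v_x)1_B/|B|$ and let the box $B$ grow.
Since $(1-\hJ)^{-1}$ is integrable, \eqref{eq:GD} holds for $S_x-m$ and
arbitrary finitely supported $v$, and by continuity for all summable $v$. In
particular, for a unit vector $v$ and finitely many real numbers $a_x$,
\begin{equation}\label{eq:subG}
 \E_P\exp\sum_xa_x(\xi_x,v)\le\exp\Big(\frac12\sum_{x,y}a_xa_y\Gamma(x-y)\Big),
 \qquad \widehat\Gamma=\frac\beta n\,\frac{\hJ^2}{1-\hJ}.
\end{equation}
Note that $0\le\Gamma(x)\le\Gamma(0)=\beta\eps/n$.

We first prove \eqref{eq:S1}--\eqref{eq:S3} for $P$. The bound \eqref{eq:S1} is
immediate from \eqref{eq:subG}. Also $\sigma$ has a density at most
$n\widehat\Gamma$, so \eqref{eq:S2} follows from Lemma~\ref{lem:kernel}(c) and
\eqref{eq:scales}. For \eqref{eq:S3}, let
$T_{xy}=\sqrt{\psi(x)}\,\Gamma(x-y)\sqrt{\psi(y)}$. This is a positive operator
with $\Tr T=\beta\eps/n$. By Lemma~\ref{lem:kernel}(b),
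\[
 \Tr T^2\le\Gamma(0)\int\widehat\psi^2\,\widehat\Gamma
 \le C\eps\,(\eps-G(\theta_1))\le C\eps^2\tau^{1/4}=:\zeta^2 .
\]
In \eqref{eq:subG} take $a_x=\sqrt{\psi(x)/(2\zeta)}\,g_x$ with independent
standard Gaussians $g_x$, and average over them. After letting the finite set
of sites increase to $\mathbb Z^d$, we get
\[
 \E_P\,e^{Y_v/(4\zeta)}\le\det\Big(1-\frac T{2\zeta}\Big)^{-1/2}
 \le\exp\Big(\frac{\Tr T}{4\zeta}+\frac18\Big),
\]
which implies \eqref{eq:S3}.

We have now bounded the averages, over the ergodic components, of finitely many
nonnegative quantities. By Markov's inequality there is a component in which
all the bounds hold with larger constants.

In any component, \eqref{eq:eta} gives
\[
 \beta(e-|m|^2)=\E(S_0,\xi_0)=\E\big(\nabla w(h_0)-\nabla w(\beta m),\xi_0\big),
\]
which lies between $0$ and $C\|\xi\|_2^2$. This is the first part of
\eqref{eq:S4}. Finally, $\int\hJ=J(0)=0$, so $\int(1-\hJ)^{-1}=1+\eps$. Hence
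$1-\E_P|m|^2=\E_P|S_0-m|^2\le(1+\eps)/\beta$. Since $\E_P|m|^2\le e$, the
second part follows.
\end{proof}

\subsection{Mean field bounds}

The next lemma is the argument of Biskup and Chayes \cite{BC}, combined with
Theorem~\ref{thm:MF}.

\begin{lemma}\label{lem:BC}
For the state in Proposition~\ref{prop:state} we have
$\varphi(\beta)\le p(\beta)\le\Phi_\beta(\beta m)+C\eps$. Consequently,
\begin{equation}\label{eq:BC}
 c(\beta-1)_+^{1+1/N}+c|m|^{2N+2}\le\tfrac12\beta(\beta-1)|m|^2+C\eps .
\end{equation}
\end{lemma}

\begin{proof}
By the variational principle, $p(\beta)$ is the maximum of $\beta e/2-H/n$ over
translation invariant states, where $H$ is the relative entropy per site with
respect to Haar measure. Gibbs states attain the maximum. The product of the
laws proportional to $e^{n(h,S)}dS$ gives
\[
 p(\beta)\geq\tfrac\beta2|\nabla w(h)|^2-(h,\nabla w(h))+w(h)\geq\Phi_\beta(h).
\]
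For our state, $H$ is at least the relative entropy of the law of $S_0$, which
is at least $n((\beta m,m)-w(\beta m))$. Thus
$p(\beta)\le\Phi_\beta(\beta m)+\frac\beta2(e-|m|^2)$. Now use \eqref{eq:S4}
and Theorem~\ref{thm:MF}(b),(c).
\end{proof}

We record two consequences of \eqref{eq:BC} and \eqref{eq:scales}:
\begin{equation}\label{eq:betarange}
 |m|\le C\tau\ \Longrightarrow\ \beta-1\le C\eps^{N/(N+1)},\qquad\quad
 |m|\geq c\tau\ \Longrightarrow\ 1-\beta\le C\eps/\tau^2 .
\end{equation}

\section{Proof of Theorem \ref{thm:EOS}}\label{sec:EOS}

In this section constants may also depend on $a$ and $A$. We work in the state
of Proposition~\ref{prop:state} with $e=u^2\tau^2$. By \eqref{eq:S4} and
\eqref{eq:betarange}, $|m|=u\tau(1+o(1))$ and $\beta=1+o(1)$. Applying a
symmetry $S_x\mapsto US_xV$, we may assume that
\[
 m=\diag(t_1,\dots,t_N),\qquad t_1\geq\dots\geq t_N\geq0 .
\]
This replaces $\mathcal V$ by an isometric copy and changes nothing else.

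\subsection{The direction of the magnetization}

\begin{lemma}\label{lem:direction}
We have $\beta=1+O(\eps)$ and $t_1-t_N=O(\eps/\tau)$.
\end{lemma}

\begin{proof}
Expand $m=\E\nabla w(\beta m+\xi_0)$, using $\E\xi_0=0$, \eqref{eq:S1} and
$\nabla^3w(h)=O(|h|)$. This gives $m=\nabla w(\beta m)+O(\tau\eps)$. Put
$b_i=\beta^2(t_i^2-|m|^2)$, so that $\sum_ib_i=0$ and $|b|=O(\tau^2)$. By
Lemma~\ref{lem:taylor}(d), for every $i$ with $t_i\geq c\tau$,
\begin{equation}\label{eq:stat}
 \frac\lambda2\,b_i=1-\frac1\beta+O(\tau^2|b|+\eps).
\end{equation}
This applies to $i=1$. We claim that it applies to all $i$.

If $N\geq3$, then $\eps^{N/(N+1)}=O(\tau^3)$. So \eqref{eq:betarange} and
\eqref{eq:stat} give $|b|\le(N-1)b_1=o(\tau^2)$, and the claim follows. If
$N=2$, then $\lambda/2=4/3$. Now \eqref{eq:stat} and \eqref{eq:S4} give
$\frac43b_1\le|m|^2+o(\tau^2)$, and therefore
$\beta^2t_2^2=\beta^2|m|^2-b_1\geq(\frac14-o(1))|m|^2$. This proves the claim.

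Summing \eqref{eq:stat} over $i$ gives $1-1/\beta=O(\tau^2|b|+\eps)$. Inserting
this in \eqref{eq:stat} gives $|b|=O(\eps)$, and the lemma follows.
\end{proof}

From now on we put
\[
 t=(I,m)=u\tau(1+o(1)),\qquad s=\beta t,\qquad \delta_x=h_x-sI .
\]
Then $\delta_x=\xi_x+\E\delta_0$, and
\begin{equation}\label{eq:delta}
 \E\delta_0\in L,\qquad |\E\delta_0|=O(\eps/\tau)=o(\sqrt\eps),\qquad
 \|\delta\|_6\le C\sqrt\eps,\qquad \|h\|_6\le C\tau .
\end{equation}

We will use \eqref{eq:eta} in the following way. For each site $y$,
\begin{equation}\label{eq:split}
 \delta_0=\delta^{(y)}+\beta J(y)\eta_y,
\end{equation}
where $\delta^{(y)}$ is the conditional expectation of $\delta_0$ given the
spins other than $S_y$.

\subsection{Local averages of quadratic forms}

\begin{lemma}\label{lem:quad}
For every fixed quadratic form $f$ on $\M$,
\[
 \Big\|\psi*f(\delta)-\frac\eps n\sum_if(E_i)\Big\|_2=o(\eps).
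\]
\end{lemma}

\begin{proof}
By \eqref{eq:delta} we may replace $\delta$ by $\xi$. It then suffices to prove
that $\|Y_v-\eps/n\|_2=o(\eps)$ for $v\in\mathcal V$. We first show that
\begin{equation}\label{eq:saturate}
 \E Y_v=\|(\xi,v)\|_2^2\geq(1-o(1))\,\eps/n .
\end{equation}
Let $X=K_{\theta_1}*\eta$. By \eqref{eq:split}, \eqref{eq:hess0} and
Lemma~\ref{lem:kernel}(b),
\begin{equation}\label{eq:cross}
 \E\,(X_0,v)(\xi_0,v)=\beta G(\theta_1)\,\E(\eta_0,v)^2=(1+o(1))\,\eps/n .
\end{equation}
Next write $\eta=(S-m)-\xi-\rho$, where $\rho_x$ is $\nabla w(h_x)-h_x$ minus
its mean. By \eqref{eq:hess0} and \eqref{eq:S1},
\[
 \|\rho\|_2\le C\big\|(\tau+|\xi|)^2|\xi|\big\|_2\le C\tau^2\sqrt\eps .
\]
The field $K_{\theta_1}*(S-m-\xi)$ is obtained from $\xi$ by the Fourier
multiplier $(\beta^{-1}-\hJ)/(\theta_1+1-\hJ)$. This is at most one in absolute
value, because $|\beta^{-1}-1|\le\theta_1$. Hence
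\[
 \|(X,v)\|_2\le\|(\xi,v)\|_2+\theta_1^{-1}\|\rho\|_2
 =\|(\xi,v)\|_2+o(\sqrt\eps).
\]
Together with \eqref{eq:cross} and the Cauchy--Schwarz inequality, this proves
\eqref{eq:saturate}.

By \eqref{eq:S3}, the positive part of $Y_v-\eps/n$ is $o(\eps)$ in $L^2$. By
\eqref{eq:saturate}, the negative part is then $o(\eps)$ in $L^1$. The negative
part is bounded by $\eps/n$, so it is also $o(\eps)$ in $L^2$.
\end{proof}

\subsection{The massive components}

Define $R_x=(\nabla w(h_x))^L-\chi\delta_x^L$, with $\chi$ as in
Lemma~\ref{lem:taylor}(a). Lemma~\ref{lem:taylor}(b) and \eqref{eq:delta} give
$\|R-sq(\delta)\|_2=o(\tau\eps)$. Since $\sum_iq(E_i)=0$, Lemma~\ref{lem:quad}
yields
\[
 \|R\|_2\le C\tau\eps,\qquad \|\psi*R\|_2=o(\tau\eps).
\]
Let $\Pi$ be the spectral projection of the group of translations onto the set
$\{k:1-\hJ(k)\le\theta_1\}$. On this set $\widehat\psi\geq\frac14$, and so
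\begin{equation}\label{eq:lowR}
 \|\Pi R\|_2=o(\tau\eps).
\end{equation}

We have $S^L=\chi\delta^L+R+\eta^L$ and $\delta^L=\beta J*S^L$. Define $\theta$
by $1+\theta=1/(\beta\chi)$. By Lemmas~\ref{lem:taylor}(a) and
\ref{lem:direction},
\begin{equation}\label{eq:theta}
 \theta=\lambda u^2\tau^2(1+o(1))>0 .
\end{equation}
All fields are bounded, so we can solve for $\delta^L$:
\begin{equation}\label{eq:linear}
 \chi\,\delta^L=K_\theta*\eta^L+K_\theta*R .
\end{equation}
We have $|\widehat K_\theta|\le1/\theta$ everywhere, and
$|\widehat K_\theta|\le1/\theta_1$ where $1-\hJ>\theta_1$. Thus \eqref{eq:lowR}
gives
\begin{equation}\label{eq:KR}
 \|K_\theta*R\|_2=o(\eps/\tau).
\end{equation}
Taking expectations in \eqref{eq:linear}, we can improve \eqref{eq:delta} to
\begin{equation}\label{eq:meandelta}
 |\E\delta_0|=o(\eps/\tau).
\end{equation}

\begin{lemma}\label{lem:moments}
We have
\[
 \lambda\,\E|\delta_0^L|^2=G(\theta)+o(\eps\tau^\nu),\qquad
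 \E(\delta_0^L,\delta_0\delta_0^*)=o(\eps\tau^{1+\nu}).
\]
\end{lemma}

\begin{proof}
Pair \eqref{eq:linear} at the origin with $\delta_0^L$. By \eqref{eq:split},
the first term on the right contributes $\beta G(\theta)\E|\eta_0^L|^2$. Expand
$\nabla^2w(h_0)$ around $sI$, and use $\dim L=n/\lambda$ and \eqref{eq:delta}.
This gives
\[
 \lambda\,\E|\eta_0^L|^2=\chi+O(\tau|\E\delta_0|+\|\delta\|_2^2)=\chi+O(\eps).
\]
The second term contributes $\E(R_0,(K_\theta*\delta^L)_0)$. By \eqref{eq:S2},
\eqref{eq:delta} and \eqref{eq:scales},
\[
 \|K_\theta*\delta\|_2\le\|K_\theta*\xi\|_2+\theta^{-1}|\E\delta_0|
 \le C\tau^{\nu-1}+C\eps\tau^{-3}\le C\tau^{\nu-1}.
\]
Splitting with $\Pi$, we bound this contribution by
\[
 \|\Pi R\|_2\,\|K_\theta*\delta\|_2+\theta_1^{-1}\|R\|_2\|\delta\|_2
 =o(\eps\tau^\nu)+O(\eps\tau^{(3+\nu)/2})=o(\eps\tau^\nu).
\]
Since $\beta=1+O(\eps)$ and $\eps^2=o(\eps\tau^\nu)$, the first claim follows.

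Now pair \eqref{eq:linear} with $\delta_0\delta_0^*$. By \eqref{eq:KR}, the
second term contributes $o(\eps^2/\tau)=o(\eps\tau^{1+\nu})$. For the first
term, \eqref{eq:split} gives
\[
 \E(\eta_y^L,\delta_0\delta_0^*)=\beta J(y)\,
 \E\big(\eta_y^L,\ \eta_y\delta^{(y)*}+\delta^{(y)}\eta_y^*\big)+O(J(y)^2).
\]
Condition on the spins other than $S_y$. By \eqref{eq:hess0}, the conditional
expectation on the right is a fixed linear function of $\delta^{(y)}$, up to an
error $O(|h_y|^2|\delta^{(y)}|)$. We have $\E\delta^{(y)}=\E\delta_0$. So
\eqref{eq:meandelta}, \eqref{eq:delta} and Lemma~\ref{lem:kernel}(a) give,
uniformly in $y$,
\[
 |\E(\eta_y^L,\delta_0\delta_0^*)|
 \le J(y)\big(o(\eps/\tau)+C\tau^2\sqrt\eps+C\eps\big)=J(y)\,o(\tau^{1+\nu}).
\]
Summing against $K_\theta(y)$ and using $G(\theta)\le\eps$ proves the second
claim.
\end{proof}

\subsection{Conclusion}

We insert Lemma~\ref{lem:taylor}(c) in the identity
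$t=\E(I,\nabla w(sI+\delta_0))$. The linear term has mean zero because
$\E\delta_0\in L$. By \eqref{eq:delta} and \eqref{eq:scales}, the remainder has
mean
\[
 O(\tau^{2N-1}\eps+\tau^2\eps^{3/2}+\tau\eps^2+\eps^{5/2})
 =o(\eps\tau^{1+\nu}).
\]
With Lemma~\ref{lem:moments} we obtain
$t=\omega'(s)-sG(\theta)+o(\eps\tau^{1+\nu})$. Divide by $s=\beta t$, and use
\eqref{eq:omega} and $\eps\tau^\nu\asymp\tau^{2N}$. This gives
\[
 1-\frac1\beta=G(\theta)+c_Nu^{2N}\tau^{2N}+o(\tau^{2N}).
\]
The left-hand side is $\beta-1+O(\eps^2)$. By Lemma~\ref{lem:kernel}(b),
\eqref{eq:theta} and $\kappa\tau^\nu=\tau^{2N}$,
\[
 G(\theta)=\eps-\lambda^{\nu/2}u^\nu\tau^{2N}+o(\tau^{2N}).
\]
This proves \eqref{eq:EOS}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\mathcal E$ be the set of all values $e^\pm(\beta)$ with
$\beta\in[\frac12,2]$, and consider the intervals
\[
 \mathcal I_1=u_*^2\tau^2\,\big[\tfrac1{12},\tfrac5{12}\big],\qquad
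 \mathcal I_2=u_*^2\tau^2\,\big[\tfrac7{12},\tfrac{11}{12}\big].
\]
Suppose that $\mathcal E$ meets $\mathcal I_1$ at an inverse temperature
$\beta_1$, and $\mathcal I_2$ at $\beta_2$. Convexity of $p$ implies
$\beta_1\le\beta_2$. On the other hand, the function
$c_Nu^{2N}-\lambda^{\nu/2}u^\nu$ is strictly decreasing on $[0,u_*]$ by
\eqref{eq:constants}. So Theorem~\ref{thm:EOS} gives
$\beta_1-\beta_2\geq(c-o(1))\tau^{2N}$, which is a contradiction for small
$\kappa$. Hence $\mathcal E$ misses one of the two intervals. Call that
interval $[e',e'']$.

By \eqref{eq:BC} and \eqref{eq:S4}, we have $e^\pm(\frac12)\le C\eps<e'$ and
$e^\pm(2)\geq c>e''$ for small $\kappa$. Let
\[
 \beta_*=\sup\{\beta\in[\tfrac12,2]:e^-(\beta)<e'\}.
\]
The function $e^-$ is nondecreasing and left continuous, so
$e^-(\beta_*)\le e'$ and $\beta_*<2$. For $\beta\in(\beta_*,2]$ we have
$e^-(\beta)>e''$, and hence $e^+(\beta_*)\geq e''$. Thus the jump at $\beta_*$
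is at least $e''-e'=\frac13u_*^2\tau^2$.

Proposition~\ref{prop:state} provides the two states, with
$|m^\pm|^2=e^\pm(\beta_*)+O(\kappa)$. Since $|m^-|\le C\tau$ and
$|m^+|\geq c\tau$, \eqref{eq:betarange} shows that
\[
 -C\eps/\tau^2\le\beta_*-1\le C\eps^{N/(N+1)}.
\]
In particular $\beta_*\to1$. Finally, \eqref{eq:BC} gives
$|m^+|^{2N+2}\le C\eps^{N/(N+1)}|m^+|^2+C\eps$, and so
$e^+(\beta_*)\le C\eps^{1/(N+1)}$. \qed

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:MF} and \eqref{eq:omega} explain why Haar measure is a good
place to look for a fluctuation-induced transition. The preferred directions
are the multiples of unitary matrices, and along them the Landau expansion has
no terms of order $4,6,\dots,2N$. Transverse to them, the quartic term gives a
mass to $N^2-1$ components. No parameter has to be tuned for this. For $N=1$
there are no such components, and the mechanism is absent.

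Several questions remain open. We do not treat the nearest neighbor model on
$\mathbb Z^3$, nor $N=2$ in Case B, and our threshold $\kappa_0$ is not
explicit. We prove a jump of the energy and of the magnetization, but we do not
prove that the smaller magnetization $m^-$ is exactly zero. Finally,
Theorem~\ref{thm:main} concerns the models \eqref{eq:model} only. It does not
decide whether other three-dimensional models with the same symmetry can have a
continuous transition, as proposed for $N=2$ in \cite{PV}.

\end{document}
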